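\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[Bernoulli-type functionals in Carnot groups of any step]{Sharp regularity for almost minimizers of one- and two-phase Bernoulli-type functionals in Carnot groups of any step}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every Carnot group and for every $1<p<\infty$, almost minimizers of
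$$\int_\Omega\Big(|\nabla_{\G}u|^p+q_+\chi_{\{u>0\}}+q_-\chi_{\{u<0\}}\Big)\,dx$$
are shown to be locally Lipschitz continuous if they are nonnegative or if $q_+-q_-$ is Dini continuous. The Dini condition, which is superfluous in $\R^n$ for $p=2$, is sharp in every non-abelian group. The proof includes the $C^{1,\alpha}$ regularity of $p$-harmonic functions in Carnot groups of arbitrary step.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

The purpose of this paper is to find the optimal interior regularity of almost minimizers of Bernoulli-type functionals on Carnot groups.

In $\R^n$, minimizers are Lipschitz continuous by the work of Alt and Caffarelli \cite{AC} for one phase, and of Alt, Caffarelli and Friedman \cite{ACF} for two phases. David and Toro \cite{DT} extended both results to almost minimizers, with merely bounded coefficients. Their two-phase proof, like that of \cite{ACF}, rests on the Alt--Caffarelli--Friedman (ACF) monotonicity formula. De Silva and Savin \cite{DS} treated one phase by a dichotomy argument, which was adapted to $p$-growth in \cite{DFFV}. Two-phase minimizers and viscosity solutions were studied without the ACF formula in \cite{DK,DS2,BF}. Recently De Philippis, Hirsch and Nahon \cite{DHN} found a general approach to the potential $\chi_{\{u\ne0\}}$. They remark that it does not seem to cover two phases with different weights.

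In Carnot groups, the results known to us concern nonnegative functions and step two. Ferrari, Forcillo and Merlino \cite{FFM} proved the Lipschitz continuity of almost minimizers for $p=2$, and Ferrari and Merlino \cite{FM} for $p>2Q/(Q+2)$, where $Q$ is the homogeneous dimension. There are two obstacles to going further. First, the natural ACF functional is not monotone \cite{FF,FG}. Second, gradient estimates for $p$-harmonic functions are available in step two \cite{Zh,MZ,CM}, whereas in general Carnot groups even their Lipschitz continuity is listed as open in \cite{CCZ}.

Our setting is as follows. Let $\G$ be a Carnot group of any step, with Carnot--Carath\'eodory distance $d$ and horizontal gradient $\nabla=\nabla_\G$. Let $1<p<\infty$, let $q_\pm:\G\to[0,1]$ be Borel functions, and set
$$J(u,\Omega):=\int_\Omega\Big(|\nabla u|^p+q_+\chi_{\{u>0\}}+q_-\chi_{\{u<0\}}\Big)\,dx .$$
Bounded nonnegative coefficients reduce to this case on multiplying $u$ by a constant. We write $\lambda:=q_+-q_-$ and fix a nondecreasing $\mu:(0,\infty)\to[0,2]$ with
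\begin{equation}\label{mod}
|\lambda(x)-\lambda(y)|\le\mu(d(x,y))\qquad\text{for }x\neq y.
\end{equation}
The choice $\mu\equiv2$ is always allowed.

\begin{defin}
Let $\omega:(0,1]\to[0,\infty)$ be nondecreasing. A function $u\in HW^{1,p}(B_1)$ is an almost minimizer of $J$ in $B_1$ with gauge $\omega$ if
$$J(u,B_r(x))\le(1+\omega(r))\,J(v,B_r(x))$$
whenever $\overline{B_r(x)}\subset B_1$ and $u-v\in HW^{1,p}_0(B_r(x))$. If $\omega\equiv0$, we call $u$ a minimizer.
\end{defin}

\begin{thm}\label{main}
Let $u$ be an almost minimizer of $J$ in $B_1$, and assume that $I:=\int_0^1\sqrt{\omega(s)}\,\frac{ds}s<\infty$. There is $C=C(\G,p,I)$ such that the following hold.

\emph{(a)} For $x\in B_{1/2}$ and $0<r\le1/4$,
\begin{equation}\label{growth}
\fint_{B_r(x)}|\nabla u|^p\le C\Big(1+\int_{B_1}|\nabla u|^p+\int_r^1\mu(s)\,\frac{ds}s\Big).
\end{equation}
In particular, $u$ is locally Lipschitz continuous if $\int_0^1\mu(s)\frac{ds}s<\infty$. In every case it has local modulus of continuity $r\log^{1/p}(1/r)$.

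\emph{(b)} If $u\ge0$, then, with no continuity assumption on $q_\pm$,
$$\|\nabla u\|_{L^\infty(B_{1/2})}\le C\Big(1+\min\big\{u(0),\|\nabla u\|_{L^p(B_1)}\big\}\Big).$$
\end{thm}

The main theorems of \cite{FFM,FM} are contained in (b), with $q_+=1$, $q_-=0$ and $\omega(r)=\kappa r^\beta$. There, the uniform bound near a zero of $u$ holds in a ball whose radius depends on $u$. Here it holds in $B_{1/2}$.

In view of \cite{DT}, one might expect the last term of \eqref{growth} to be removable. It is not, in any non-abelian group, even for minimizers. The condition on $\omega$ is sharp too.

\begin{thm}\label{sharp}
Let $1<p<\infty$.

\emph{(a)} Let $\G$ be non-abelian and let $\mu:(0,\infty)\to(0,1]$ be concave and nondecreasing. There are $q_\pm$ satisfying \eqref{mod}, a unit vector $e$ of the first layer, and a continuous minimizer $u$ in $B_1$ with $u(0)=0$, with the following property. For each $r\in(0,1)$ there is $a(r)>0$ such that
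$$a(r)^p\ge c\int_r^1\mu(s)\,\frac{ds}s\qquad\text{and}\qquad|u(x)-a(r)\,e\cdot x^{(1)}|\le\frac{a(r)\,r}4\quad\text{in }B_r,$$
where $c=c(\G,p)>0$. Thus $u$ is not Lipschitz near $0$ if $\int_0^1\mu(s)\frac{ds}s=\infty$.

\emph{(b)} Let $\G$ be arbitrary, $q_+=1$ and $q_-=0$. If $\omega\le1$, $\sqrt\omega$ is concave and $I=\infty$, there is a positive almost minimizer with gauge $\omega$ that is not Lipschitz near $0$.
\end{thm}

So, for $p=2$, the two-phase theorem of David and Toro holds in a Carnot group if and only if the group is abelian. We also obtain a strengthening of \cite{FF,FG}: the ACF functional need not even be bounded.

\begin{cor}\label{acf}
Let $\G$ be non-abelian, and let $\Gamma$ be the fundamental solution of its sub-Laplacian. There is a continuous $u\in HW^{1,2}(B_1)$, harmonic in $\{u\ne0\}$ and with $u(0)=0$, such that
$$\frac1{r^4}\int_{B_r}|\nabla u^+|^2\,\Gamma\,dx\int_{B_r}|\nabla u^-|^2\,\Gamma\,dx\ge c\log^2\frac1r\qquad\text{for }0<r<1.$$
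\end{cor}

Theorem \ref{main} with $q_\pm=0$ already contains the Lipschitz continuity of $p$-harmonic functions, so we have to prove this first. Put $V(z):=|z|^{(p-2)/2}z$ and
$$\E_f(x,r):=\min_\xi\Big(\fint_{B_r(x)}|V(\nabla f)-V(\xi)|^2\Big)^{1/2}.$$

\begin{thm}\label{pharm}
There are $\gamma\in(0,1)$ and $C$, depending only on $\G$ and $p$, such that every $p$-harmonic $h\in HW^{1,p}(B_1)$ satisfies
$$\E_h(x,r)\le Cr^\gamma\,\E_h(0,1)\qquad\text{for }x\in B_{1/2},\ 0<r\le1/2.$$
In particular, $\nabla h$ is locally H\"older continuous.
\end{thm}

Theorem \ref{pharm} is derived from a Liouville theorem by the blow-up scheme of Simon \cite{Si}. The Liouville theorem is proved by induction on the step, by showing that slowly growing solutions are invariant under the last layer. Using the center in this way is classical for linear problems \cite{Ma}, and Capogna \cite{Ca} worked down from the center for equations with quadratic growth.

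For Theorem \ref{main} we keep the strategy of \cite{DS,DS2,FFM}: either the slope is bounded, or flatness improves. The improvement comes from an identity that calibrates the two-plane solutions, in the spirit of the Modica--Mortola trick \cite{Mo}. As in \cite{DHN}, the zero set is controlled through the vanishing of the gradient on it. Theorem \ref{sharp}(a) comes from the fact that, unlike in $\R^n$, the normal derivative of the fundamental solution need not vanish on a vertical hyperplane through its pole. We do not address the regularity of the free boundary.

Section \ref{s2} collects the tools, and Section \ref{s3} proves Theorem \ref{pharm}. Section \ref{s4} contains the dichotomy, which is iterated in Section \ref{s5}. The examples are built in Section \ref{s6}. Constants are called universal if they depend only on $\G$ and $p$. Unless otherwise stated, $C$, $c$ and the constants implicit in $\approx$ and $O(\cdot)$ are universal.

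\section{Notation and preliminary results}\label{s2}

\subsection{Carnot groups}
We refer to \cite{BLU}. Let $\mathfrak g_1\oplus\dots\oplus\mathfrak g_k$ be the stratified Lie algebra of $\G$, and let $X_1,\dots,X_m$ be an orthonormal basis of $\mathfrak g_1$. Then $\nabla=(X_1,\dots,X_m)$, and we set $X_e:=\sum e_iX_i$. We use exponential coordinates, with first-layer part $x^{(1)}=(x_1,\dots,x_m)$. Lebesgue measure is bi-invariant, $d$ is a geodesic distance, $\|x\|:=d(0,x)$, and $\delta_r$ are the dilations. A function $c+\xi\cdot x^{(1)}$ is called affine with slope $\xi$. These are the functions with constant horizontal gradient.

The quotient of $\G$ by a graded ideal contained in $\mathfrak g_2\oplus\dots\oplus\mathfrak g_k$ is a Carnot group with the same first layer. The projection $\pi$ satisfies $\nabla(f\circ\pi)=(\nabla f)\circ\pi$ and $\pi(B_r(x))=B_r(\pi x)$.

If $u$ is an almost minimizer, then so is $u_{x,r}(y):=u(x\,\delta_ry)/r$, with coefficients $q_\pm(x\,\delta_r\,\cdot)$, gauge $\omega(r\,\cdot)$ and modulus $\mu(r\,\cdot)$.

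\subsection{Horizontal Sobolev spaces}
The space $HW^{1,q}$ consists of the $f\in L^q$ with $\nabla f\in L^q$, and $HW^{1,q}_0$ is the closure of $C^\infty_c$ in it. For $1\le q<\infty$, the Poincar\'e inequality, the embedding into $L^{q'}$ for some $q'>q$, and Rellich's theorem hold on balls \cite{Je,GN}. By telescoping, at Lebesgue points,
\begin{equation}\label{tele}
\Big|f(x)-\fint_{B_r(x)}f\Big|\le Cr\sum_{i\ge0}2^{-i}\fint_{B_{2^{-i}r}(x)}|\nabla f|.
\end{equation}
Integration along a geodesic from $0$ to $g$ gives
\begin{equation}\label{transl}
\|f(\cdot\,g)-f\|_{L^p(B_r)}\le\|g\|\,\|\nabla f\|_{L^p(B_{r+\|g\|})}.
\end{equation}
We also use that $\nabla f=0$ a.e.\ on $\{f=0\}$, that $\int\nabla f=0$ for $f\in HW^{1,p}_0$, and that $u^\pm-v^\pm\in HW^{1,p}_0$ whenever $u-v\in HW^{1,p}_0$.

\subsection{Algebraic inequalities}
For $z,\xi\in\R^m$ and $a,t\ge0$, let
$$\A(z):=|z|^{p-2}z,\qquad\varphi_a(t):=(a+t)^{p-2}t^2,\qquad\RR(z,\xi):=|z|^p+(p-1)|\xi|^p-p\,\A(\xi)\cdot z .$$
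It is well known (see \cite{DE}) that
\begin{equation}\label{equiv}
\begin{split}
|V(z)-V(\xi)|^2&\approx\RR(z,\xi)\approx\varphi_{|\xi|}(|z-\xi|)\approx(|z|+|\xi|)^{p-2}|z-\xi|^2\\
&\approx(\A(z)-\A(\xi))\cdot(z-\xi)\approx|\A(z)-\A(\xi)|\,|z-\xi| .
\end{split}
\end{equation}
Since $t^p\le t\le\tau+t^2/\tau$ for $t\in[0,1]$ and $\tau>0$, it follows that
\begin{equation}\label{interp}
|z-z'|^p\le\tau(|z|+|z'|)^p+C\tau^{-1}|V(z)-V(z')|^2 .
\end{equation}
If $a=|\xi|>0$ and $b=a^{p/2}$, then
\begin{gather}
\frac{|z-z'|}a\le C\,\frac{|V(z)-V(z')|}b+C\,\frac{|V(z)-V(\xi)|^2+|V(z')-V(\xi)|^2}{b^2},\label{two}\\
|\A(z)-\A(\xi)-D\A(\xi)(z-\xi)|\le Ca^{-1}\varphi_a(|z-\xi|).\label{lin}
\end{gather}
Indeed, within distance $a/2$ of $\xi$ these follow from \eqref{equiv} and Taylor's formula. If $|z-\xi|\ge a/2$, they follow from $\varphi_a(|z-\xi|)\approx|z-\xi|^p$.

\subsection{$p$-harmonic functions}
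A function $h\in HW^{1,p}_{loc}$ is $p$-harmonic if $\int\A(\nabla h)\cdot\nabla\phi=0$ for all test functions $\phi$. By \cite{CDG} and the Poincar\'e inequality, there is a universal $\sigma\in(0,1)$ such that, for $h$ $p$-harmonic in $B_1$ and $r\le1/2$,
\begin{equation}\label{dgnm}
\osc_{B_r}h\le Cr^\sigma\min\Big\{\osc_{B_1}h,\|\nabla h\|_{L^p(B_1)}\Big\},\qquad\|\nabla h\|_{L^p(B_{1/2})}\le C\osc_{B_1}h .
\end{equation}
Moreover $\sup_{B_{1/2}}h\le C\inf_{B_{1/2}}h$ if $h\ge0$.

The $p$-harmonic replacement of $w$ in a ball $B$ is the $p$-harmonic $h$ with $w-h\in HW^{1,p}_0(B)$. For every $\xi$ it satisfies
\begin{equation}\label{repl}
\int_B|V(\nabla w)-V(\nabla h)|^2\approx\int_B\big(|\nabla w|^p-|\nabla h|^p\big)=\int_B\big(\RR(\nabla w,\xi)-\RR(\nabla h,\xi)\big),
\end{equation}
because the middle term equals $\int_B\RR(\nabla w,\nabla h)$.

\section{Regularity of $p$-harmonic functions}\label{s3}

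We begin with the Liouville theorem.

\begin{prop}\label{liou}
There is a universal $\e_0\in(0,1)$ with the following property. If $h$ is $p$-harmonic in $\G$ and $\osc_{B_1(x)}h\le K(1+\|x\|)^{\e_0}$ for some $K$ and all $x$, then $h$ is affine.
\end{prop}

\begin{proof}
Write $\e=\e_0$. We argue by induction on the step $k$. If $k=1$, the Euclidean estimate \cite{DB,Le} gives
$$[\nabla h]_{C^{0,\alpha}(B_R)}\le CR^{-1-\alpha}\osc_{B_{2R}}h\le CKR^{\e-\alpha}\qquad(R\ge1)$$
for some $\alpha=\alpha(m,p)>0$. So any $\e<\alpha$ works.

Let $k\ge2$, and fix $g\in\exp\mathfrak g_k$ with $\|g\|\le1$. This element is central, and $\|g^N\|=N^{1/k}\|g\|\le N^{1/2}$ for $N\ge1$. The function $h_g(x):=h(xg)=h(gx)$ is $p$-harmonic. We set
$$w:=h_g-h,\qquad F:=|\nabla h|+|\nabla h_g|,\qquad\nu(t,R):=|\{w>t\}\cap B_R|.$$
Fix levels $0<s<t<t'$, let $v:=(w-t)^+$, and let $R$ be large. In this proof $C$ and $c$ may depend on $K$ and on the levels, but not on $R$, while $\kappa$ denotes universal exponents. By \eqref{dgnm} and chaining along geodesics, for $x,y\in B_{5R}$,
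\begin{equation}\label{l1}
|h(x)-h(y)|\le CR^\e\max\{d(x,y)^\sigma,d(x,y)\},\qquad\|F\|_{L^p(B_1(x))}\le CR^\e .
\end{equation}
In particular, in $B_{4R}$ we have $|w|\le CR^\e$, and $|w(x)-w(y)|\le CR^\e d(x,y)^\sigma$ when $d(x,y)\le1$.

\step{Step 1: energy on a superlevel set.}
Let $S:=\{w>t\}\cap B_{3R}$, and take a maximal $1$-separated subset of $S$, with $n$ points. The unit balls centered at these points cover $S$. The concentric balls of radius $cR^{-\e/\sigma}$ are disjoint and lie in $\{w>s\}\cap B_{4R}$. Hence
\begin{equation}\label{l2}
\int_S(1+F^p)\le CnR^{p\e}\le CR^{\kappa\e}\,\nu(s,4R).
\end{equation}
Let $\eta$ be a cutoff between $B_{2R}$ and $B_{3R}$ with $|\nabla\eta|\le C/R$. Testing the difference of the equations for $h_g$ and $h$ with $\eta v$, we get
$$\int_{S\cap B_{2R}}|V(\nabla h_g)-V(\nabla h)|^2\le\frac CR\int_SF^{p-1}w\le CR^{-1+\kappa\e}\,\nu(s,4R).$$
By \eqref{interp} with $\tau=R^{-1/2}$ and \eqref{l2},
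\begin{equation}\label{l3}
\int_{B_{2R}}|\nabla v|^p\le CR^{-1/2+\kappa\e}\,\nu(s,4R).
\end{equation}

\step{Step 2: a Poincar\'e inequality along the center.}
Let $N:=\lceil C_1R^{2\e}\rceil$. If $C_1$ is large, then for all large $R$ and all $x\in B_R$, \eqref{l1} gives
$$\sum_{i=0}^{N-1}w(xg^i)=h(xg^N)-h(x)\le CR^\e N^{1/2}\le Nt .$$
Thus $v(xg^i)=0$ for some $i<N$, and so $v(x)\le\sum_{i<N}|v(xg^{i+1})-v(xg^i)|$. Since $N^{1/2}\le R/2$ for large $R$, \eqref{transl} yields
$$\|v\|_{L^p(B_R)}\le N\|\nabla v\|_{L^p(B_{2R})}.$$
Combining this with \eqref{l3} and taking $\e$ universally small, we obtain
\begin{equation}\label{l4}
\nu(t',R)\le CR^{-1/2+\kappa\e}\,\nu(s,4R)\le CR^{-1/4}\,\nu(s,4R).
\end{equation}

\step{Step 3: passing to the quotient.}
Given $t'>0$, apply \eqref{l4} $j=4Q+1$ times, along a fixed decreasing sequence of positive levels. This gives $\nu(t',R)\le CR^{-j/4}|B_{4^jR}|\to0$ as $R\to\infty$. Hence $w\le0$. The same argument for $g^{-1}$ gives $w\ge0$.

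Therefore $h$ is invariant under $\exp\mathfrak g_k$, and $h=\bar h\circ\pi$ for a function $\bar h$ on $\G/\exp\mathfrak g_k$, a group of step $k-1$. The function $\bar h$ is $p$-harmonic. To see this, test the equation with $(\phi\circ\pi)\,\zeta$, where $\zeta$ is a test function of the last-layer coordinates with integral one, and note that $\nabla\zeta$ has zero integral on each fiber. Since $\pi$ maps balls onto balls, $\bar h$ satisfies the same growth condition as $h$. If $\e$ does not exceed the exponent of the quotient, then $\bar h$ is affine, and so is $h$.
\end{proof}

The next lemma supplies strong convergence in the blow-up argument.

\begin{lem}\label{strong}
Let $h_j$ be $p$-harmonic in $B_3$, and let $\ell_j$ be affine with slope $\xi_j$. Suppose that $\int_{B_2}|V(\nabla h_j)-V(\xi_j)|^2$ is bounded and that $G_j:=\varphi_{|\xi_j|}(|h_j-\ell_j|)\to0$ in measure on $B_2$. Then $\int_{B_1}|V(\nabla h_j)-V(\xi_j)|^2\to0$.
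\end{lem}

\begin{proof}
Let $f_j:=h_j-\ell_j$, $\varphi:=\varphi_{|\xi_j|}$, $\psi(t):=\varphi(t)/t$ and $\bar p:=\max\{2,p\}$. The function $\psi$ is increasing, $\varphi'\le C\psi$, and $\psi(\eta s)\ge\eta^{\bar p-1}\psi(s)$ for $\eta\in[0,1]$. Distinguishing the cases $t\le\tau\eta s$ and $t>\tau\eta s$, we find for $\tau\in(0,1)$
\begin{equation}\label{young}
\eta^{\bar p-1}\psi(s)\,t\le\tau\eta^{\bar p}\varphi(s)+\tau^{1-\bar p}\varphi(t).
\end{equation}
Test the equation with $\eta^{\bar p}f_j$, where $\eta$ is a cutoff between $B_1$ and $B_2$. By \eqref{equiv} and \eqref{young},
$$\int_{B_1}\varphi(|\nabla f_j|)\le C\int_{B_2}G_j .$$
It remains to show that the right side tends to zero. By \eqref{young} with $\eta=1$, we have $|\nabla G_j|\le C\tau G_j+C_\tau\varphi(|\nabla f_j|)$. For large $j$ we have $G_j\le1$ on half of $B_2$, so the Poincar\'e inequality gives $\int_{B_2}G_j\le C+C\int_{B_2}|\nabla G_j|$. Taking $\tau$ small, we see that $G_j$ is bounded in $HW^{1,1}(B_2)$, hence in $L^{q}(B_2)$ for some $q>1$. Thus $G_j\to0$ in $L^1(B_2)$.
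\end{proof}

From now on $\gamma:=\e_0/4$.

\begin{lem}\label{comp}
For every $\tau>0$ there is $R\ge1$ with the following property. If $h$ is $p$-harmonic in $B_R$, and $\E_h(x,r)\le r^\gamma$ whenever $r\ge1$ and $\|x\|+r\le R$, then $\E_h(0,1)\le\tau$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples $h_j$ with $R_j\to\infty$. Let $\xi_j$ realize $\E_{h_j}(0,1)$, and put $a_j:=|\xi_j|$. We compare averages on dyadic balls centered at $0$ and at $x$. For fixed $x$ and $r\ge1$, and all large $j$, this gives
\begin{equation}\label{c1}
\fint_{B_r(x)}|V(\nabla h_j)-V(\xi_j)|^2\le C(r+\|x\|)^{2\gamma}.
\end{equation}
We pass to subsequences freely, and show that $\E_{h_j}(0,1)\to0$, a contradiction.

\step{Case 1: $a_j$ is bounded.}
Normalize $h_j(0)=0$. By \eqref{c1} and \eqref{dgnm}, $h_j\to h$ locally uniformly. Test the difference of the equations for $h_i$ and $h_j$ with $\eta(h_i-h_j)$, where $\eta$ is a cutoff. This shows that $V(\nabla h_j)$ is a Cauchy sequence in $L^2_{loc}$. So $\nabla h_j\to\nabla h$ in $L^p_{loc}$, and $h$ is $p$-harmonic in $\G$. By \eqref{c1} and \eqref{dgnm}, $\osc_{B_1(x)}h\le K(1+\|x\|)^{2\gamma/p}$ for some $K$. Hence $h$ is affine by Proposition \ref{liou}, and $\E_{h_j}(0,1)\to0$.

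\step{Case 2: $a_j\to\infty$.}
Let $b_j:=a_j^{p/2}$ and assume that $\xi_j/a_j\to e$. Put $\phi_j:=(b_j/a_j)(h_j-\ell_j)$, where $\ell_j$ is affine with slope $\xi_j$ and $\int_{B_1}\phi_j=0$. Note that
$$\varphi_{a_j}(a_jt/b_j)=(1+t/b_j)^{p-2}t^2 .$$
So \eqref{c1} gives $\fint_{B_r}|\nabla\phi_j|^q\le Cr^{2\gamma}$, with $q:=\min\{2,p\}$. Thus $\phi_j\to\phi$ weakly in $HW^{1,q}_{loc}$ and strongly in $L^q_{loc}$. By \eqref{lin} and \eqref{c1}, for each test function $\zeta$,
$$\Big|\int D\A(\xi_j/a_j)\nabla\phi_j\cdot\nabla\zeta\Big|\le C_\zeta\,b_j^{-1}\to0 .$$
Hence $\phi$ is harmonic for the sub-Laplacian associated with the positive definite matrix $D\A(e)=\mathrm{Id}+(p-2)\,e\otimes e$. The interior estimates for sub-Laplacians \cite{BLU} and the Poincar\'e inequality give
$$\sup_{B_r}|X_iX_l\phi|\le C_e\,r^{-1}\fint_{B_{2r}}|\nabla\phi|\le C_e'\,r^{2\gamma-1}\to0\qquad\text{as }r\to\infty .$$
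So $\phi$ is affine. Let $\xi_j'$ be the slope of $\ell_j':=\ell_j+(a_j/b_j)\phi$. Then $|\xi_j'|/a_j\to1$, the difference $V(\xi_j')-V(\xi_j)$ is bounded, and
$$\varphi_{|\xi_j'|}(|h_j-\ell_j'|)\approx(1+|\phi_j-\phi|/b_j)^{p-2}|\phi_j-\phi|^2\to0\quad\text{in measure on }B_2 .$$
Lemma \ref{strong} gives $\E_{h_j}(0,1)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pharm}]
Let $\beta:=Q/2+\gamma$ and $\varrho(x):=1-\|x\|$, and let $R$ be given by Lemma \ref{comp} for $\tau=2^{-\beta-1}$. For $s\in(0,1)$ set
$$\Theta_s:=\sup\big\{\varrho(x)^\beta r^{-\gamma}\E_h(x,r):\ s\le r\le\varrho(x)\big\}.$$
This is finite, since $\E_h(x,r)\le r^{-Q/2}\E_h(0,1)$. For the same reason, the pairs with $r\ge\varrho(x)/(2R)$ contribute at most $(2R)^\beta\E_h(0,1)$.

Consider a pair with $s\le r<\varrho(x)/(2R)$. If $r'\ge r$ and $d(x,y)+r'\le Rr$, then $\varrho(y)\ge\varrho(x)/2\ge r'$, and so
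$$\E_h(y,r')\le2^\beta\varrho(x)^{-\beta}\Theta_s\,(r')^\gamma .$$
Lemma \ref{comp}, applied to a multiple of $h_{x,r}$, shows that this pair contributes at most $\tau2^\beta\Theta_s=\Theta_s/2$.

Therefore $\Theta_s\le(2R)^\beta\E_h(0,1)$, and the estimate follows on letting $s\to0$. By Campanato's characterization \cite{MS}, $V(\nabla h)$ is locally H\"older continuous. So is $\nabla h$, since $V^{-1}$ is locally H\"older continuous.
\end{proof}

\section{Dichotomy results}\label{s4}

We first estimate the set where two functions with a large common slope have different signs.

\begin{lem}\label{sign}
Let $w,h\in HW^{1,p}(B_1)$ with $w-h\in HW^{1,p}_0(B_1)$, and let $b:=|V(\xi)|>0$. Then $S:=\{w>0\}\triangle\{h>0\}$ satisfies, with norms in $L^2(B_1)$,
$$|S|\le\frac Cb\|V(\nabla w)-V(\nabla h)\|+\frac C{b^2}\Big(\|V(\nabla w)-V(\xi)\|^2+\|V(\nabla h)-V(\xi)\|^2\Big).$$
\end{lem}

\begin{proof}
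The function $f:=|w^+-h^+|$ belongs to $HW^{1,p}_0(B_1)$, so $\int\xi\cdot\nabla f=0$. Almost everywhere, $\nabla f=\nabla w$ on $S_1:=\{w>0\ge h\}$, $\nabla f=\nabla h$ on $S_2:=\{h>0\ge w\}$, and $|\nabla f|\le|\nabla w-\nabla h|$ elsewhere. With $a:=|\xi|$, it follows that
$$a|S|\le\int_{S_1}|\nabla w-\xi|+\int_{S_2}|\nabla h-\xi|+\int_{B_1}|\nabla w-\nabla h| .$$
For the last integral use \eqref{two}. For the first two use its consequence $|z-\xi|\le a/2+Cab^{-2}|V(z)-V(\xi)|^2$, and absorb $a|S|/2$.
\end{proof}

Fix $\lambda_0\in[-1,1]$, and let $M\ge1$ be a large universal constant to be chosen. For $\xi\in\R^m$ and a function $v$, define
$$b_\xi:=\max\{|V(\xi)|,M\},\qquad\theta_\xi:=\Big(1+\frac{\lambda_0}{(p-1)b_\xi^2}\Big)^{1/p},\qquad v_\xi:=\frac{v^+}{\theta_\xi}-v^- .$$
We require $M^2\ge2/(p-1)$, so that $\theta_\xi\approx1$. The distance of $u$ from a two-plane solution is measured by
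$$E(r,\xi):=\Big(\fint_{B_r}|V(\nabla u_\xi)-V(\xi)|^2\Big)^{1/2}.$$

\begin{prop}\label{dich}
There are universal $\rho\in(0,1/4]$, $M\ge1$ and $C_0\ge1$ with the following property. Let $\bar\omega\ge0$ and $\bar\mu\in[0,2]$. Assume that $|\lambda-\lambda_0|\le\bar\mu$ in $B_1$, and that $J(u,B_1)\le(1+\bar\omega)J(v,B_1)$ whenever $u-v\in HW^{1,p}_0(B_1)$. Given $\xi$, put $E:=E(1,\xi)$ and $b:=b_\xi$. Then there is $\xi'$ such that $|V(\xi')-V(\xi)|\le C_0E$ and
$$E(\rho,\xi')\le\frac E2+C_0\sqrt{\bar\omega}\,(b+E)+C_0\,\mathsf e,\qquad\mathsf e:=\begin{cases}\bar\mu/b&\text{if }|V(\xi)|\ge M,\\1&\text{if }|V(\xi)|<M.\end{cases}$$
\end{prop}

\begin{proof}
The constants $C$ in this proof do not depend on $\rho$ or $M$. Let $\theta:=\theta_\xi$ and $w:=u_\xi$, and let $h$ be the $p$-harmonic replacement of $w$ in $B_1$. Our competitor is $v:=\theta h^+-h^-$, for which $v_\xi=h$. By \eqref{repl},
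\begin{equation}\label{d1}
\fint_{B_1}|V(\nabla h)-V(\xi)|^2\le CE^2 .
\end{equation}
Almost minimality gives $J(u,B_1)-J(v,B_1)\le\bar\omega J(u,B_1)\le C\bar\omega(b+E)^2$. We will show that $Y:=\|V(\nabla w)-V(\nabla h)\|_{L^2(B_1)}$ satisfies
\begin{equation}\label{d2}
Y\le C\big(E/M+\sqrt{\bar\omega}\,(b+E)+\mathsf e\big).
\end{equation}
For a function $f$, let $g_f:=\theta$ on $\{f>0\}$ and $g_f:=1$ elsewhere. Then $\nabla f=g_f\nabla f_\xi$ and $|g_f^p-1|\le C/b^2$.

\step{Step 1: bounded slope.}
If $|V(\xi)|<M$, then $b=M$. We use only that the potential is bounded, and find
$$\int_{B_1}\big(g_u^p|\nabla w|^p-g_v^p|\nabla h|^p\big)\le C\bar\omega(b+E)^2+C .$$
Replacing $g_u$ and $g_v$ by $1$ costs at most $CM^{-2}(M^2+E^2)$. Now \eqref{repl} gives \eqref{d2}.

\step{Step 2: large slope and calibration.}
If $|V(\xi)|\ge M$, then $b^2=|\xi|^p$, so that $(p-1)(g_f^p-1)|\xi|^p=\lambda_0\chi_{\{f>0\}}$. By the definition of $\RR$,
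\begin{equation}\label{calib}
|\nabla f|^p+\lambda_0\chi_{\{f>0\}}=g_f^p\,\RR(\nabla f_\xi,\xi)-(p-1)|\xi|^p+p\,\A(\xi)\cdot\nabla\big(\theta^{p-1}f^+-f^-\big).
\end{equation}
The last two terms have the same integral for $f=u$ and for $f=v$. Moreover,
\begin{equation}\label{pot}
q_+\chi_{\{f>0\}}+q_-\chi_{\{f<0\}}=q_-+\lambda\chi_{\{f>0\}}-q_-\chi_{\{f=0\}} .
\end{equation}
With $S$ as in Lemma \ref{sign}, we obtain
$$\int_{B_1}\big(g_u^p\,\RR(\nabla w,\xi)-g_v^p\,\RR(\nabla h,\xi)\big)\le C\bar\omega(b+E)^2+\bar\mu|S|+|\{u=0\}\cap B_1| .$$
By \eqref{d1}, replacing $g_u$ and $g_v$ by $1$ now costs only $CE^2/b^2$. Since $\nabla w=0$ a.e.\ on $\{u=0\}$, that set has measure at most $CE^2/b^2$. Finally, $|S|\le CY/b+CE^2/b^2$ by Lemma \ref{sign}. So \eqref{repl} yields
$$Y^2\le C\big(E^2/b^2+\bar\omega(b+E)^2+\bar\mu Y/b\big),$$
which implies \eqref{d2}.

\step{Step 3: updating the slope.}
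Define $\xi'$ by $V(\xi')=\fint_{B_\rho}V(\nabla h)$, and let $b':=b_{\xi'}$. By \eqref{d1}, $|V(\xi')-V(\xi)|\le C\rho^{-Q/2}E$. By Theorem \ref{pharm},
$$\Big(\fint_{B_\rho}|V(\nabla w)-V(\xi')|^2\Big)^{1/2}\le C\rho^\gamma E+C\rho^{-Q/2}Y .$$
We have $V(\nabla u_{\xi'})=\tau V(\nabla w)$, where $\tau=(\theta_\xi/\theta_{\xi'})^{p/2}$ on $\{u>0\}$ and $\tau=1$ elsewhere. Here $\tau\le C$, and
$$|\tau-1|\,|V(\xi')|\le C\,|b^{-2}-b'^{-2}|\,b'\le CM^{-2}|b-b'|\le CM^{-2}\rho^{-Q/2}E .$$
Together with \eqref{d2}, this gives
$$E(\rho,\xi')\le C\big(\rho^\gamma+\rho^{-Q/2}M^{-1}\big)E+C\rho^{-Q/2}\big(\sqrt{\bar\omega}\,(b+E)+\mathsf e\big).$$
Choose first $\rho$ small and then $M$ large.
\end{proof}

\section{Lipschitz continuity of almost minimizers and proof of Theorem \ref{main}}\label{s5}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: proof of \emph{(a)}.}
Fix $x\in B_{1/2}$. Let $\lambda_0:=\lambda(x)$, $r_j:=\rho^j/4$, $\omega_j:=\omega(r_j)$ and $\mu_j:=\mu(r_j)$. Starting from $\xi_0=0$, apply Proposition \ref{dich} successively to $u_{x,r_j}$. We obtain slopes $\xi_j$. Let $b_j:=b_{\xi_j}$, let $E_j$ be the quantity $E(1,\xi_j)$ for $u_{x,r_j}$, and let $\mathsf e_j\le2$ be the corresponding error. Since $b_{j+1}\le b_j+C_0E_j$, the quantity $N_j:=b_j+4C_0E_j$ satisfies
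$$N_{j+1}\le(1+C\sqrt{\omega_j})N_j-C_0E_j+4C_0^2\,\mathsf e_j .$$
If $E_j\ge8C_0$, the last two terms have nonpositive sum. If $E_j<8C_0$ and $N_j\ge L:=2M+64C_0^2$, then $b_j>N_j/2\ge M$, and so $\mathsf e_j\le2\mu_j/N_j$. If $N_j<L$, then $N_{j+1}\le(1+C\sqrt{\omega_j})L'$, where $L':=L+8C_0^2$. In all cases, $P_j:=\max\{N_j,L'\}^2$ satisfies
$$P_{j+1}\le(1+C\sqrt{\omega_j})^2(P_j+C\mu_j).$$
By monotonicity, $\sum_j\sqrt{\omega_j}\le CI$ and $\sum_{i<j}\mu_i\le C\int_{r_j}^1\mu(s)\frac{ds}s$. Hence
$$\fint_{B_{r_j}(x)}|\nabla u|^p\le CP_j\le Ce^{CI}\Big(1+\int_{B_1}|\nabla u|^p+\int_{r_j}^1\mu(s)\,\frac{ds}s\Big).$$
This proves \eqref{growth}. The other assertions in (a) follow from Lebesgue's differentiation theorem and \eqref{tele}.

\step{Step 2: reduction for nonnegative functions.}
From now on $u\ge0$, and constants may depend on $I$. If $v$ is a competitor for $u$, then so is $v^+$. It follows that $u$ remains an almost minimizer when $q_-$ is replaced by $q_+$. So (a) applies with $\mu=0$. Writing $L(x,r):=\|\nabla u\|_{L^\infty(B_r(x))}$, we get by scaling
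\begin{equation}\label{n1}
L(x,r/2)^p\le C\Big(1+\fint_{B_r(x)}|\nabla u|^p\Big)\qquad\text{if }B_r(x)\subset B_1 .
\end{equation}
It remains to bound the gradient in terms of $u(0)$.

\step{Step 3: an approximate gradient estimate.}
We claim that for each $\e>0$ there are $r_\e$ and $C_\e$ such that
\begin{equation}\label{n2}
L(x,r/8)\le C_1\frac{u(x)}r+\e L(x,r)+C_\e\qquad\text{if }r\le r_\e,\ \overline{B_r(x)}\subset B_1,
\end{equation}
with $C_1$ independent of $\e$. Rescale $B_r(x)$ to $B_1$, put $L:=L(x,r)$, and let $h\ge0$ be the $p$-harmonic replacement of $u$. Recall that $\sqrt{\omega(r)}\log(1/r)\le I$. For small $r$, \eqref{repl} gives $\|V(\nabla u)-V(\nabla h)\|_{L^2}^2\le C(\omega(r)L^p+1)$. So, by \eqref{interp} and the Poincar\'e inequality, for any $\e'>0$ and all $r$ small in terms of $\e'$ and $I$,
$$\|u-h\|_{L^p(B_1)}+\|\nabla(u-h)\|_{L^p(B_1)}\le\e'L+C_{\e'} .$$
By \eqref{dgnm} and Harnack's inequality, for $\tau\in(0,1/2)$,
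$$\|\nabla h\|_{L^p(B_{1/4})}\le C\fint_{B_\tau}h\le C\big(u(0)+\tau L+\tau^{-Q/p}\|u-h\|_{L^p(B_1)}\big).$$
Choosing $\tau$ and then $\e'$ small, and using \eqref{n1}, we obtain \eqref{n2}.

\step{Step 4: conclusion.}
Let $\vartheta:=15/16$, and fix $\beta>0$ with $\vartheta^\beta(1+C_1)\le1/2$. Take $x_0\in B_{1/2}$ and set
$$R:=\min\{r_\e,1/4\},\qquad\varrho(y):=R-d(x_0,y),\qquad\Theta:=\big\|\varrho^{\beta+1}\nabla u\big\|_{L^\infty(B_R(x_0))}<\infty .$$
For $y\in B_R(x_0)$, \eqref{n2} with $r=\varrho(y)/2$ gives
\begin{equation}\label{n3}
\varrho(y)\,L\big(y,\varrho(y)/16\big)\le2C_1u(y)+2^{\beta+1}\e\,\Theta\,\varrho(y)^{-\beta}+C_\e R .
\end{equation}
On a geodesic from $x_0$ to $y$, choose points $y_0=x_0,\dots,y_n=y$ with $\varrho(y_i)=\vartheta^iR$ for $i<n$ and $\vartheta^nR\le\varrho(y)\le\vartheta^{n-1}R$. Then $d(y_i,y_{i+1})\le\varrho(y_i)/16$. By \eqref{n3}, the numbers $U_i:=(\vartheta^iR)^\beta u(y_i)$ satisfy
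$$U_{i+1}\le\tfrac12U_i+2^{\beta+1}\e\,\Theta+C_\e R^{\beta+1}.$$
Hence $\varrho(y)^\beta u(y)\le C(R^\beta u(x_0)+\e\Theta+C_\e R^{\beta+1})$. Inserting this into \eqref{n3}, we find that $\Theta$ obeys the same bound, with $C$ independent of $\e$.

Now fix $\e$ with $C\e\le1/2$, which also fixes $R$. We get $L(x_0,R/2)\le C(1+u(x_0))$ for every $x_0\in B_{1/2}$. A bounded number of applications of this estimate along a geodesic from $0$ to $x_0$ gives $1+u(x_0)\le C(1+u(0))$. This proves (b).
\end{proof}

\section{Optimality and proof of Theorem \ref{sharp}}\label{s6}

Let $\G$ be non-abelian, and let $\pi:\G\to\HH$ be its quotient by the ideal $\mathfrak w\oplus\mathfrak g_3\oplus\dots\oplus\mathfrak g_k$, where $\mathfrak w$ is a hyperplane of $\mathfrak g_2$. After an orthogonal change of basis in $\mathfrak g_1$, the group $\HH$ is $\R^m\times\R$ with the law
$$(x,t)(x',t')=\Big(x+x',\ t+t'+\frac12\sum_{i=1}^n\beta_i\,(x_{2i-1}x'_{2i}-x_{2i}x'_{2i-1})\Big),$$
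where $n\ge1$ and $\beta_i\ne0$. The following lemma allows us to work in $\HH$.

\begin{lem}\label{lift}
If $u$ minimizes $J(\cdot,B_3)$ in $\HH$ for its boundary values, then $\tilde u:=u\circ\pi$ is a minimizer in $B_1\subset\G$ for the coefficients $q_\pm\circ\pi$.
\end{lem}

\begin{proof}
Let $\phi\in HW^{1,p}_0(B_1)$ on $\G$, extended by zero. The energy change produced by $\phi$ is the sum of those produced by $\phi^+$ and $-\phi^-$. So we may assume that $\phi$ has one sign, say $\phi\ge0$; the other case is symmetric.

The ball $B_1$ meets each fiber of $\pi$ in a set of measure less than some $T$. Let $\phi^*(y,\cdot)$ be the nonincreasing rearrangement on $(0,T)$ of the restriction of $\phi$ to $\pi^{-1}(y)$. By equimeasurability, the change of the potential term produced by $\phi$ is the integral over $\tau\in(0,T)$ of the change produced by $\phi^*(\cdot,\tau)$.

For $f,f'\ge0$ in $L^p$ with supports of measure less than $T$, and $c\in\R$, we have
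\begin{equation}\label{rearr}
\int\big(|c+f^*-f'^*|^p-|c|^p\big)\le\int\big(|c+f-f'|^p-|c|^p\big).
\end{equation}
Indeed, after subtracting a linear term, whose integral is unchanged, this is the inequality $\int\Phi(f^*-f'^*)\le\int\Phi(f-f')$ for convex $\Phi\ge0$ with $\Phi(0)=0$; see \cite[Theorem 3.5]{LL}.

Right translation by $\exp(sX_e)$ maps fibers to fibers and preserves their measure. Apply \eqref{rearr} on each fiber to $f=\phi(\cdot\exp(sX_e))/s$ and $f'=\phi/s$, with $s>0$. With $c=0$, we see that $\nabla\phi^*\in L^p(\HH\times(0,T))$. So $\phi^*(\cdot,\tau)\in HW^{1,p}_0(B_3)$ for a.e.\ $\tau$. With $c$ equal to the difference quotient of $u$, we get in the limit $s\to0$
$$\int_0^T\!\!\int_{\HH}\big(|X_e(u+\phi^*)|^p-|X_eu|^p\big)\le\int_\G\big(|X_e(\tilde u+\phi)|^p-|X_e\tilde u|^p\big).$$
Average over unit vectors $e$, noting that the average of $|z\cdot e|^p$ is a positive multiple of $|z|^p$. The energy change produced by $\phi$ is therefore at least
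$$\int_0^T\big(J(u+\phi^*(\cdot,\tau),B_3)-J(u,B_3)\big)\,d\tau\ge0 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}\emph{(a)}]
By Lemma \ref{lift} and the properties of $\pi$, it suffices to construct the example in $\HH$, as a minimizer in $B_3$, with $e=e_1$. In this proof $Q\ge4$ is the homogeneous dimension of $\HH$.

Let $\Pi:=\{x_1=0\}$, and call $\exp(\R X_1)$ the axis. Let $\sigma_1$ change the signs of $t$ and of all $x_i$ with $i$ even. Let $\sigma_2$ change the signs of $x_3,\dots,x_m$. These maps are commuting isometric automorphisms and fix the axis pointwise. The only horizontal vectors fixed by both are the multiples of $e_1$.

\step{Step 1: the kernel.}
Let $A_0:=D\A(e_1)=\mathrm{diag}(p-1,1,\dots,1)$ and $\mathcal L:=-\mathrm{div}_{\HH}(A_0\nabla)$. The fundamental solution $\Gamma$ of $\mathcal L$ is positive, smooth away from $0$, homogeneous of degree $2-Q$, and satisfies $\Gamma(x^{-1})=\Gamma(x)$; see \cite[Chapter 5]{BLU}. By uniqueness it is invariant under $\sigma_1$ and $\sigma_2$. Define
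$$K(x):=\frac d{ds}\Big|_{s=0}\Gamma(\exp(-sX_1)\,x)=-\partial_{x_1}\Gamma-\tfrac12\beta_1x_2\,\partial_t\Gamma .$$
Then $K$ is homogeneous of degree $1-Q$ and invariant under $\sigma_1$ and $\sigma_2$. Moreover $\mathcal LK=0$ away from $0$, and $X_1f(0)=\int K\,\mathcal Lf$ for $f\in C_c^\infty$.

The key fact is that $K\not\equiv0$ on $\Pi$. Indeed, on $\{x_3=\dots=x_m=0\}$, inversion followed by $\sigma_1$ changes only the sign of $x_1$. So $\Gamma$ is even in $x_1$ there, and $K=-\frac12\beta_1\partial_t\Gamma$ along the line $t\mapsto(e_2,t)$. On this line $\Gamma$ is positive and tends to zero, so it is not constant.

Take $\eta\in C^\infty_c(B_1)$ with $0\le\eta\le1$ and $\eta=1$ on $B_{1/2}$. With $\rho$ from Proposition \ref{dich}, set
$$\psi:=\mathcal L\big((1-\eta)K\big),\qquad\phi:=(\eta-\eta\circ\delta_{1/\rho})K .$$
Both belong to $C^\infty_c(B_1)$. Applying the formula for $X_1f(0)$ to a cutoff of $x_1$, we get $\int x_1\psi=1$. By homogeneity, for $f\in HW^{1,p}(B_1)$,
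\begin{equation}\label{s1}
\int f_{0,\rho}\,\psi-\int f\psi=\int f\,\mathcal L\phi=\int A_0\nabla f\cdot\nabla\phi .
\end{equation}

\step{Step 2: the coefficients.}
Let $\varrho(x)$ be the distance from $x$ to the axis. Define $\lambda:=0$ on the axis and, elsewhere,
$$\lambda(x):=-c_0\,\mu(\varrho(x))\,\varrho(x)^{Q-1}K\big(\exp(-x_1X_1)\,x\big).$$
This function is invariant under $\sigma_1$, $\sigma_2$ and left translations along the axis. Modulo these translations, $\{\varrho=1\}$ is compact. So homogeneity and the concavity of $\mu$ give
$$|\lambda|\le Cc_0\,\mu(\varrho),\qquad|\nabla\lambda|\le Cc_0\,\mu(\varrho)/\varrho .$$
Use the first bound when $d(x,y)\ge\varrho(x)/2$ and the second otherwise. For a small universal $c_0$, we obtain \eqref{mod} and $|\lambda|\le1/2$. We take $q_-:=1/2$ and $q_+:=1/2+\lambda$.

Put $\lambda_r:=\lambda\circ\delta_r$. In $B_1$ we have $\mu(r\varrho)\ge\varrho\,\mu(r)$, by concavity. Also $\eta-\eta\circ\delta_{1/\rho}$ is nonnegative and equals $1$ on $B_{1/2}\setminus B_\rho$. Therefore
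\begin{equation}\label{s2a}
-\int_\Pi\lambda_r\phi\ge c\,\mu(r).
\end{equation}
Since $1/\varrho$ is locally integrable on $\Pi$, we also have, for $\tau>0$,
\begin{equation}\label{s2b}
\int_{B_1\cap\{|x_1|\le\tau\}}\big(|\lambda_r|+|\nabla\lambda_r|\big)\le C\tau\mu(r).
\end{equation}

\step{Step 3: the minimizer.}
Let $\Lambda$ be a large universal constant, to be chosen last. No other constant will depend on it. By the direct method, $J(\cdot,B_4)$ has a minimizer $u$ with boundary values $\Lambda x_1$. The identity
$$J(\max\{u,v\},B_4)+J(\min\{u,v\},B_4)=J(u,B_4)+J(v,B_4)$$
shows that the maximum of two minimizers is a minimizer. So we may take $u$ invariant under $\sigma_1$ and $\sigma_2$. It is continuous by Theorem \ref{main}.

By \eqref{repl}, $\int_{B_4}|V(\nabla u)-V(\Lambda e_1)|^2\le C$. Comparison with $p$-harmonic replacements and Theorem \ref{pharm} give $\E_u(y,\tau s)\le\frac12\E_u(y,s)+C$ for a universal $\tau$. Hence
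\begin{equation}\label{bmo}
\E_u(y,s)\le C\qquad\text{for }y\in B_3,\ s\le1 .
\end{equation}

Let $f=u_{x,r}$ with $x\in B_1$ and $r\le1$. Suppose that $\fint_{B_1}|V(\nabla f)-V(ae_1)|^2\le C$ and $b:=a^{p/2}\ge1$. For $y\in B_1$ and $s\le1$, \eqref{bmo} gives $\fint_{B_s(y)}|V(\nabla f)-V(ae_1)|^2\le C\log^2(2/s)$. By \eqref{two} and \eqref{tele}, it follows that
\begin{equation}\label{flat}
\osc_{B_1}(f-ax_1)\le Ca/b .
\end{equation}

Apply this to $f=u$ and $a=\Lambda$. By \eqref{two} and the Poincar\'e inequality, $\|u-\Lambda x_1\|_{L^1(B_4)}\le C\Lambda^{1-p/2}$. So $|u-\Lambda x_1|\le C\Lambda^{1-p/2}$ in $B_1$. For large $\Lambda$, $u$ therefore vanishes at a point of the axis in $B_{1/2}$. We translate this point to the origin, which preserves the coefficients and the symmetries. Now $u(0)=0$, and $u$ is a minimizer in $B_3$.

By symmetry, $\fint_{B_r}V(\nabla u)=b(r)e_1$ for a real number $b(r)$. Put $E(r):=\E_u(0,r)\le C$. We have
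$$|b(1)-\Lambda^{p/2}|\le C,\qquad|b(r')-b(r)|\le C\quad\text{for }\rho r\le r'\le r\le1 .$$
When $b(r)$ is large, let $a(r):=b(r)^{2/p}$. Then \eqref{flat}, and Proposition \ref{dich} with $\lambda_0=\bar\omega=0$, give
\begin{equation}\label{s3}
|u_{0,r}-a(r)x_1|\le C\,\frac{a(r)}{b(r)}\ \text{ in }B_1,\qquad E(\rho r)\le\frac{E(r)}2+C\,\frac{\mu(r)}{b(r)} .
\end{equation}

\step{Step 4: the first variation.}
Let $\alpha(r):=\int u_{0,r}\,\psi$. Fix $r\le1$ such that $b(r)$ is large. Write $a,b,E,\mu$ for the values at $r$, and put $D:=E+\mu/b\le C$ and $T:=\alpha(\rho r)-\alpha(r)$. We claim that
\begin{equation}\label{s4}
\frac ba\,T\ge c\,\frac\mu b-Cb^{-1/4}D .
\end{equation}
Compare $f:=u_{0,r}$ with $v:=f+s(a/b)\phi$, where $s:=b^{-1/4}D$. Write
$$|\nabla v|^p-|\nabla f|^p=p\int_0^1\A\big(\nabla f+\tau\nabla(v-f)\big)\cdot\nabla(v-f)\,d\tau ,$$
and expand $\A$ around $ae_1$ by \eqref{lin}. Constant vectors contribute nothing to the integral, and $a^{p-1}/b=b/a$. With \eqref{s1}, we obtain
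\begin{equation}\label{s5}
\int_{B_1}\big(|\nabla v|^p-|\nabla f|^p\big)=p\,s\,\frac ba\,T+O\big(s^2+sE^2/b\big).
\end{equation}
By \eqref{pot}, the change of the potential term is at most
$$\int_{B_1}\lambda_r\,\chi+CE^2/b^2,\qquad\chi:=\chi_{\{v>0\}}-\chi_{\{f>0\}} .$$
By \eqref{s3}, both $f$ and $v$ have the sign of $x_1$ outside a slab $\Sigma:=B_1\cap\{|x_1|\le C/b\}$. So $\chi$ is supported in $\Sigma$, and \eqref{two} gives
$$\Big|\int\lambda_r\,\chi\Big(1-\frac{X_1f}a\Big)\Big|\le C\mu\Big(\frac{E\,|\Sigma|^{1/2}}b+\frac{E^2}{b^2}\Big)\le Cb^{-1/2}D^2 .$$
Next, $\chi X_1f=X_1(v^+-f^+)-s(a/b)\chi_{\{v>0\}}X_1\phi$. We integrate by parts along the integral curves of $X_1$. On each of them, $\lambda_r$ is locally Lipschitz. This gives
$$\frac1a\int\lambda_r\,\chi X_1f=-\frac1a\int(v^+-f^+)X_1\lambda_r-\frac sb\int_{\{v>0\}}\lambda_rX_1\phi .$$
Outside $\Sigma$ we have $v^+-f^+=s(a/b)\phi\,\chi_{\{x_1>0\}}$, and everywhere $|v^+-f^+|\le Csa/b$. By \eqref{s2b}, the right side equals
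$$-\frac sb\int_{\{x_1>0\}}X_1(\lambda_r\phi)+O\Big(\frac{s\mu}{b^2}\Big)=\frac sb\int_\Pi\lambda_r\phi+O\Big(\frac{sD}b\Big).$$
Collecting these estimates, and using minimality, \eqref{s5} and \eqref{s2a}, we find
$$0\le s\Big(p\,\frac ba\,T-c\,\frac\mu b\Big)+C\big(s^2+sD/b+b^{-1/2}D^2\big).$$
Dividing by $s$ gives \eqref{s4}.

\step{Step 5: growth of the slope.}
Let the index $j$ denote evaluation at $r=\rho^j$, and suppose that $b_j$ is large. By \eqref{s3}, $|\alpha_j-a_j|\le Ca_j/b_j$, and so $|\alpha_j^{p/2}-b_j|\le C$. The same holds for $j+1$. By the mean value theorem, $\alpha_{j+1}^{p/2}-\alpha_j^{p/2}$ is $\alpha_{j+1}-\alpha_j$ times a factor comparable to $b_j/a_j$.

Put $P_j:=\alpha_j^{p/2}-\e E_j$, with $\e\in(0,1)$. Then $|P_j-b_j|\le C$, and \eqref{s4} and \eqref{s3} give
$$P_{j+1}-P_j\ge c\,\frac{\mu_j}{b_j}-Cb_j^{-1/4}\Big(E_j+\frac{\mu_j}{b_j}\Big)+\e\Big(\frac{E_j}2-C\,\frac{\mu_j}{b_j}\Big)\ge\frac c2\,\frac{\mu_j}{b_j}.$$
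The last inequality holds once $\e$ is fixed small and $b_j\ge M'$, for a large universal $M'$.

If $\Lambda$ is large, induction shows that $P_j$ is increasing and that $b_j\ge P_0-C\ge M'$ for all $j$. Consequently $P_{j+1}^2\ge P_j^2+c\mu_j$, and hence
$$a(r)^p=b(r)^2\ge c\int_r^1\mu(s)\,\frac{ds}s\qquad\text{for }0<r<1 .$$
The bound for $|u-a(r)x_1|$ follows from \eqref{s3}, since $b(r)$ is large.
\end{proof}

\begin{proof}[Proof of Corollary \ref{acf}]
Take $u$ from Theorem \ref{sharp}(a), with $p=2$ and $\mu\equiv1$. Being a continuous minimizer, $u$ is harmonic in $\{u\ne0\}$. In $B_r$, the function $u^\pm$ is at least $a(r)r/4$ where $\pm e\cdot x^{(1)}>r/2$, and it vanishes where $\mp e\cdot x^{(1)}>r/2$. By the Poincar\'e inequality,
$$\fint_{B_r}|\nabla u^\pm|^2\ge c\,a(r)^2\ge c\log(1/r).$$
It remains to note that $\Gamma\ge cr^{2-Q}$ in $B_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}\emph{(b)}]
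Fix $\Lambda$ with $(p-1)\Lambda^p\ge1$, and a small $\e>0$. Let $u(x):=f(x_1)$, where $f>0$ on $[-1,1]$ and
$$f'(t)=\Lambda\exp\Big(\e\int_{|t|}^1\sqrt{\omega(s)}\,\frac{ds}s\Big).$$
Then $\Lambda\le f'(t)\le\Lambda|t|^{-\e}$, and $f'(t)\to\infty$ as $t\to0$. So $u\in HW^{1,p}(B_1)$, and $u$ is not Lipschitz near $0$.

Let $B=B_r(y)\subset B_1$, let $\xi:=f'(|y_1|+r)\,e_1$, and let $v$ be a competitor in $B$. Since $\RR(0,\xi)\ge1$, we have $\int_B\RR(\nabla v^+,\xi)\ge|\{v\le0\}\cap B|$. Therefore
$$J(u,B)-J(v,B)\le J(u,B)-J(v^+,B)\le\int_B\RR(\nabla u,\xi).$$
By monotonicity and concavity, $\sqrt{\omega(s)}/s\le\sqrt{\omega(r)}\max\{1/s,1/r\}$. Hence in $B$ we have $\nabla u=\exp(\tau)\,\xi$, where
$$0\le\tau\le\e\sqrt{\omega(r)}\,\big(2+\log^+(r/|x_1|)\big),$$
and $\RR(\nabla u,\xi)\le C|\xi|^p\tau^2\exp(p\tau)$. Also $|B\cap\{|x_1|<sr\}|\le Cs|B|$ for $s>0$. For small $\e$ we conclude that
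$$\int_B\RR(\nabla u,\xi)\le C\e^2\omega(r)\,|\xi|^p|B|\le\tfrac12\,\omega(r)\,J(u,B).$$
Since $\omega\le1$, this gives $J(u,B)\le(1+\omega(r))J(v,B)$.
\end{proof}

\begin{thebibliography}{DFFV}
\bibitem[AC]{AC} H. W. Alt, L. A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. 325 (1981).
\bibitem[ACF]{ACF} H. W. Alt, L. A. Caffarelli, A. Friedman, \emph{Variational problems with two phases and their free boundaries}, Trans. Amer. Math. Soc. 282 (1984).
\bibitem[BF]{BF} M. Bayrami-Aminlouee, M. Fotouhi, \emph{Regularity in the two-phase Bernoulli problem for the $p$-Laplace operator}, arXiv:2301.11775.
\bibitem[BLU]{BLU} A. Bonfiglioli, E. Lanconelli, F. Uguzzoni, \emph{Stratified Lie groups and potential theory for their sub-Laplacians}, Springer, 2007.
\bibitem[Ca]{Ca} L. Capogna, \emph{Regularity for quasilinear equations and $1$-quasiconformal maps in Carnot groups}, Math. Ann. 313 (1999).
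\bibitem[CCZ]{CCZ} L. Capogna, G. Citti, X. Zhong, \emph{Regularity theory of quasilinear elliptic and parabolic equations in the Heisenberg group}, arXiv:2212.10605.
\bibitem[CDG]{CDG} L. Capogna, D. Danielli, N. Garofalo, \emph{An embedding theorem and the Harnack inequality for nonlinear subelliptic equations}, Comm. Partial Differential Equations 18 (1993).
\bibitem[CM]{CM} G. Citti, S. Mukherjee, \emph{Regularity of quasi-linear equations with H\"ormander vector fields of step two}, arXiv:2110.04377.
\bibitem[DT]{DT} G. David, T. Toro, \emph{Regularity of almost minimizers with free boundary}, Calc. Var. Partial Differential Equations 54 (2015).
\bibitem[DHN]{DHN} G. De Philippis, J. Hirsch, M. Nahon, \emph{Optimal regularity for vectorial, higher order and non-minimizing Bernoulli problems}, arXiv:2609.12180.
\bibitem[DS19]{DS2} D. De Silva, O. Savin, \emph{Lipschitz regularity of solutions to two-phase free boundary problems}, Int. Math. Res. Not. (2019).
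\bibitem[DS20]{DS} D. De Silva, O. Savin, \emph{Almost minimizers of the one-phase free boundary problem}, Comm. Partial Differential Equations 45 (2020).
\bibitem[DB]{DB} E. DiBenedetto, \emph{$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations}, Nonlinear Anal. 7 (1983).
\bibitem[DE]{DE} L. Diening, F. Ettwein, \emph{Fractional estimates for non-differentiable elliptic systems with general growth}, Forum Math. 20 (2008).
\bibitem[DFFV]{DFFV} S. Dipierro, F. Ferrari, N. Forcillo, E. Valdinoci, \emph{Lipschitz regularity of almost minimizers in one-phase problems driven by the $p$-Laplace operator}, arXiv:2206.03238.
\bibitem[DK]{DK} S. Dipierro, A. Karakhanyan, \emph{Stratification of free boundary points for a two-phase variational problem}, Adv. Math. 328 (2018).
\bibitem[FF]{FF} F. Ferrari, N. Forcillo, \emph{A counterexample to the monotone increasing behavior of an Alt--Caffarelli--Friedman formula in the Heisenberg group}, arXiv:2203.06232.
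\bibitem[FFM]{FFM} F. Ferrari, N. Forcillo, E. M. Merlino, \emph{Regularity for almost minimizers of a one-phase Bernoulli-type functional in Carnot groups of step two}, arXiv:2311.02975.
\bibitem[FG]{FG} F. Ferrari, D. Giovagnoli, \emph{Some counterexamples to Alt--Caffarelli--Friedman monotonicity formulas in Carnot groups}, arXiv:2401.07679.
\bibitem[FM]{FM} F. Ferrari, E. M. Merlino, \emph{Lipschitz regularity for almost minimizers of a one-phase $p$-Bernoulli-type functional in Carnot groups of step two}, arXiv:2407.00084.
\bibitem[GN]{GN} N. Garofalo, D.-M. Nhieu, \emph{Isoperimetric and Sobolev inequalities for Carnot--Carath\'eodory spaces and the existence of minimal surfaces}, Comm. Pure Appl. Math. 49 (1996).
\bibitem[Je]{Je} D. Jerison, \emph{The Poincar\'e inequality for vector fields satisfying H\"ormander's condition}, Duke Math. J. 53 (1986).
\bibitem[Le]{Le} J. L. Lewis, \emph{Regularity of the derivatives of solutions to certain degenerate elliptic equations}, Indiana Univ. Math. J. 32 (1983).
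\bibitem[LL]{LL} E. H. Lieb, M. Loss, \emph{Analysis}, 2nd ed., Amer. Math. Soc., 2001.
\bibitem[MS]{MS} R. A. Mac\'ias, C. Segovia, \emph{Lipschitz functions on spaces of homogeneous type}, Adv. Math. 33 (1979).
\bibitem[Ma]{Ma} G. A. Margulis, \emph{Positive harmonic functions on nilpotent groups}, Soviet Math. Dokl. 7 (1966).
\bibitem[Mo]{Mo} L. Modica, \emph{The gradient theory of phase transitions and the minimal interface criterion}, Arch. Rational Mech. Anal. 98 (1987).
\bibitem[MZ]{MZ} S. Mukherjee, X. Zhong, \emph{$C^{1,\alpha}$-regularity for variational problems in the Heisenberg group}, Anal. PDE 14 (2021).
\bibitem[Si]{Si} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997).
\bibitem[Zh]{Zh} X. Zhong, \emph{Regularity for variational problems in the Heisenberg group}, arXiv:1711.03284.
\end{thebibliography}
\end{document}
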